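# The sharp uniqueness threshold for viscous surface waves without surface tension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a planar layer of viscous, incompressible fluid moving under gravity between a rigid bottom and a free surface that carries no surface tension. For every smooth solution that stretches its surface at some point, we construct a continuum of other solutions with the same initial data. They have continuous velocity, obey the energy identity and require no external forcing. In the symmetric case their surfaces are graphs of class $C^{2/3}$. For graphs of class $C^\alpha$ with $\alpha>2/3$, and velocities in the same class, we prove weak–strong uniqueness. The exponent $2/3$ is therefore the exact threshold, even for arbitrarily small smooth data.

## 1. Introduction

### 1.1. Formulation of the equations in Eulerian coordinates

We work with the planar version of the problem treated by Guo and Tice [18, 19] and by Tan and Wang [28]. Let $\mathbb T=\mathbb R/2\mathbb Z$. The fluid fills the region $\Omega(t)\subset\mathbb T\times\mathbb R$ between the bottom $\Sigma_b=\{y_2=-1\}$ and a free surface $\Sigma(t)$. The surface is a Jordan curve above $\Sigma_b$ that winds once around the cylinder and varies continuously with $t$. When it is a graph we write $\Sigma(t)=\{y_2=\eta(y_1,t)\}$. With viscosity and gravity normalized to one, the equations are
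$$
\begin{cases}
\partial_tu+u\cdot\nabla u+\operatorname{div}S(p,u)=-e_2,\quad \operatorname{div}u=0&\text{in }\Omega(t),\\
S(p,u)\nu=-\sigma H\nu,\quad \mathcal V=u\cdot\nu&\text{on }\Sigma(t),\\
u=0&\text{on }\Sigma_b.
\end{cases}\tag{1.1}
$$
Here $S(p,u)=pI-\mathbb Du$ and $\mathbb Du=\nabla u+\nabla u^T$. The outer normal, curvature and normal velocity of $\Sigma(t)$ are $\nu$, $H$ and $\mathcal V$. The surface tension $\sigma$ is zero unless we say otherwise.

**Definition 1.1.** Let $Q=\{(y,t):y\in\Omega(t),\ 0<t<T\}$. We call $(u,p,\Omega)$ a *solution* on $[0,T]$ if $u\in C(\overline Q)$, $u=0$ on $\Sigma_b$, and the following hold.

(i) The $L^3(\Omega(t))$ norms of $\nabla u$, $\partial_tu$ and $p$ are essentially bounded in $t$, and
$$|u(y,t)-u(y',t)|\le C|y-y'|^{1/2}\quad\text{whenever the segment }[y,y']\text{ lies in }\Omega(t).\tag{1.2}$$

(ii) For a.e. $t$ we have $\operatorname{div}u=0$, and for all $\varphi\in H^1(\Omega(t))$ vanishing on $\Sigma_b$,
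$$\int_{\Omega(t)}S(p,u):\nabla\varphi=\int_{\Omega(t)}(\partial_tu+u\cdot\nabla u+e_2)\cdot\varphi.\tag{1.3}$$

(iii) $\partial_t\mathbf 1_Q+\operatorname{div}(\mathbf 1_Qu)=0$ in the sense of distributions on $\mathbb T\times\mathbb R\times(0,T)$.

Condition (i) is much stronger than finite energy and dissipation. The exponent in (1.2) is that of Stokes flow at a re-entrant cusp.

A solution is *regular* if its surface is a graph and $u,p,\eta$ are $C^6$ in space and time up to the boundary. It is *symmetric* if it is invariant under reflection in the line $y_1=0$. The *stretching rate* of the surface is $\kappa=\nu^\perp\cdot(\nabla u)\nu^\perp$.

### 1.2. Geometric form of the equations

Fix a regular solution $(u^*,p^*,\eta^*)$, and a point of its initial surface at which $\kappa>0$. Let $O$ be the initial domain. In Sections 2–4 we use Cartesian coordinates $x$ in which this point is the origin and the outer normal there is $e_2$. For $c\in[1,2]$ we set
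$$\ell=\ell(t)=ct^2,\qquad \Gamma_t=\{0\}\times[-\ell,0],\qquad P_t=(0,-\ell),\qquad O_t=O\setminus\Gamma_t,$$
$$V_t=\{\varphi\in H^1(O_t;\mathbb R^2):\varphi=0\text{ on }\Sigma_b\}.$$
The spaces $V_t$ increase with $t$. Gradients are taken off the slit, and $[\varphi]=\varphi|_{x_1=0^+}-\varphi|_{x_1=0^-}$ is the jump across it.

For a matrix field $\mathcal A$ and a pair $Z=(\nabla v,q)$ we write
$$\mathbb D_{\mathcal A}v=\nabla v\,\mathcal A^T+\mathcal A\,\nabla v^T,\qquad \Pi_{\mathcal A}(Z)=(qI-\mathbb D_{\mathcal A}v)\mathcal A.$$
Let $X^*$ be the flow of $u^*$, and let $v^*,q^*$ be the Lagrangian velocity and pressure. Put $\mathcal A^*=\operatorname{cof}\nabla X^*$, $Z^*=(\nabla v^*,q^*)$ and $\Pi^*=\Pi_{\mathcal A^*}(Z^*)$. Then $f^*=-\operatorname{div}\Pi^*$ is $\partial_tv^*$ plus the constant gravity term.

We look for $w(t)\in V_t$ with $w(0)=0$, and $\varpi(t)\in L^2$, such that $v=v^*+w$ and $Z=(\nabla v,q^*+\varpi)$ satisfy
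$$\int_O\Pi_{\mathcal A}(Z):\nabla\varphi=\int_O(f^*+g)\cdot\varphi\quad\text{for all }\varphi\in V_t,\qquad \mathcal A:\nabla v=0,\tag{1.4}$$
where
$$g=\partial_tw,\qquad \mathcal A=\operatorname{cof}\nabla X,\qquad X=X^*+\int_0^tw\,ds.\tag{1.5}$$
This is the Lagrangian form of (1.1) on a reference domain with a growing stress-free slit.

### 1.3. Main results

The well-posedness of free surface viscous flow goes back to Solonnikov [27] and Beale [3, 4]. Guo and Tice [18, 19] obtained global, decaying solutions without surface tension for small data. Tan and Wang [28] proved that these are the limits, globally in time, of the solutions with $\sigma>0$. In all these works uniqueness is proved among solutions whose surface is at least $C^1$. Large smooth solutions may end in a splash [9, 11], which is one reason to consider weaker classes.

In a fixed domain, a solution satisfying the energy inequality cannot branch off a smooth one. Accordingly, constructions of non-unique Leray–Hopf solutions use a singular force [1] or rough data [7, 20]. For two viscous fluids with surface tension, weak–strong uniqueness was proved by Fischer and Hensel [15]. We know of no earlier result, positive or negative, on this question for (1.1) with $\sigma=0$ and surfaces rougher than Lipschitz.

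Three other lines of work are close to ours. Cusped free surfaces occur in explicit and local solutions of the Stokes equations [6, 21, 22]. Dussan V. [14] pointed out that a bounding surface need not be a material surface. Linear Kelvin–Voigt solids on domains with prescribed growing cracks were studied in [8, 13], and in that setting it is known that crack growth may leave no trace in the energy balance.

We first state that weak–strong uniqueness fails.

**Theorem 1.2.** *Let $(u^*,p^*,\eta^*)$ be a regular solution with $\kappa>0$ at some point of its initial surface. There is $T>0$ such that for each $c\in[1,2]$ there is a solution on $[0,T]$ with the same initial data and the following properties.*

1. *The quantity*
$$\int_{\Omega(t)}\Big(\frac{|u|^2}2+y_2\Big)+\frac12\int_0^t\!\!\int_{\Omega(s)}|\mathbb Du|^2\tag{1.6}$$
*is constant in time.*
2. *For $t>0$ the curve $\Sigma(t)$ is $C^{1,1/3}$ except at two corners and at one cusp pointing into the fluid. The distance from the cusp to either corner is $ct^2(1+O(t))$. In particular, these solutions differ from one another and from the regular solution.*
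3. *Suppose that the regular solution is symmetric and that the chosen point lies on $y_1=0$. Then $\Sigma(t)$ is a graph with $|\partial_1\eta|\le C|y_1|^{-1/3}$ for $|y_1|\le1$. Hence $\eta\in L^\infty(0,T;C^{2/3})$.*

We next state that any better Hölder exponent restores uniqueness. Neither symmetry nor smallness is assumed.

**Theorem 1.3.** *Let $(u^*,p^*,\eta^*)$ be a regular solution on $[0,T]$. Let $(u,p,\eta)$ be a solution on $[0,T]$ with the same initial data, whose surface is a graph with $\eta\in L^\infty(0,T;C^\alpha)$ for some $\alpha>2/3$. Then the two solutions coincide.*

**Remark 1.4.** The branching can start at any time at which the surface is being stretched somewhere. A surface that starts flat and does not stay flat must gain length, so every such regular solution branches. Theorem 5.5 gives arbitrarily small data in $C_c^\infty$ for which both the $C^{2/3}$ non-uniqueness and the $C^\alpha$ uniqueness hold. For these data the zero surface tension limit of [28] selects one out of a continuum of solutions obeying the energy identity.

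**Remark 1.5.** In Theorem 1.2 the cusp advances through the fluid, so interior particles reach the surface. The kinematic condition does not prevent this. Extending the solutions trivially in a second horizontal variable gives the same non-uniqueness in three dimensions. Our construction is local in time, and Theorem 1.3 is proved only in the plane.

We now describe the proofs. The exponent has a simple origin. At distance $r$ behind its tip, a crack in a viscous fluid opens at a speed proportional to $r^{1/2}$. A tip that moves at finite speed therefore leaves a gap of width $r^{3/2}$.

For Theorem 1.2 we solve (1.4)–(1.5). Although $\nabla v$ is unbounded, its singular point moves, and so $\nabla X$ stays Hölder continuous. Two points then need work. First, the faces of the slit must separate. In Section 2 we reduce this to an edge crack in a half-plane, which we treat by potential theory. Second, the acceleration must be bounded in $L^3$, although $V_t$ varies and the tip is singular. In Section 3 we replace $\partial_t$ by a backward difference, in the spirit of the time-delayed problems of [5]. We then freeze the coefficients at the final time, as in the classical theory of non-autonomous equations [29]. Section 4 passes to the limit.

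For Theorem 1.3 we use a relative energy. Without surface tension there is no perimeter term with which to compare the surfaces. We use instead the Dirichlet energy of the harmonic extension of $\eta^*-\eta$ into the rough domain. In Section 5 we compute its evolution by a commutator estimate like that of Constantin, E and Titi [10], with error $O(\varepsilon^{3\alpha/2-1})$. The resulting cubic term is controlled by the cancellation behind the conserved quantities of planar Stokes flow [12]. Korn's inequality fails in Hölder domains, and we replace it by a truncation argument.

### 1.4. Notation convention

We write $\|\cdot\|_s$ for the $L^s$ norm on the domain under discussion and $(\cdot,\cdot)$ for the $L^2$ product. On slit domains, Hölder norms refer to the inner distance, which on $O_t$ is denoted by $d_t$. We set $\nabla^\perp=(-\partial_2,\partial_1)$ and $\{f,g\}=\nabla^\perp f\cdot\nabla g$. The constants in $\lesssim$ and $\asymp$ may depend on the given solutions, but not on $t$, $c$ or the approximation parameters. The small numbers $T$ and $\varepsilon_0$ in Sections 2–4 will be decreased finitely many times.

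## 2. Preliminaries

### 2.1. Time-dependent functional setting

Let $D_\delta$ be the part of $O$ within distance $\delta$ of $P_t$.

**Lemma 2.1.** *Let $0<t\le T$ and $\|\mathcal A-I\|_\infty\le\varepsilon_0$. For $z\in V_t$ and $0<\delta\le\ell$,*
$$\|z\|_2+\|\nabla z\|_2\lesssim\|\mathbb D_{\mathcal A}z\|_2,\qquad \|z\|_3\lesssim\|z\|_2^{2/3}\|\nabla z\|_2^{1/3},\tag{2.1}$$
$$\|[z]\|_{L^3(\Gamma_t\cap D_\delta)}\lesssim\delta^{1/3}\|\nabla z\|_{L^2(D_{2\delta})},\qquad \|[z]\|_{L^1(\Gamma_t)}\lesssim\ell\|\nabla z\|_2.\tag{2.2}$$
*There is a linear map $\mathcal B:L^2\to V_0$ with*
$$\mathcal A:\nabla\mathcal BG=G,\qquad \|\mathcal BG\|_{H^1}\lesssim\|G\|_2,\qquad \|\mathcal BG\|_3\lesssim\|G\|_{6/5}.\tag{2.3}$$

*Proof.* All the $V_t$ lie in one space $V_{T_0}$, and $O_{T_0}$ is a connected finite union of Lipschitz domains. The Korn and Gagliardo–Nirenberg inequalities give (2.1).

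For (2.2), apply the scaled trace and Poincaré inequalities on the two halves of $D_{2\delta}$, and use that the two traces agree below $P_t$.

Since no condition is imposed on the top, the divergence has a right inverse that vanishes on $\Sigma_b$ and is bounded from $L^s$ to $W^{1,s}(O)$ for $s=6/5$ and $s=2$. A Neumann series and the embedding $W^{1,6/5}\subset L^3$ give (2.3). ∎

We also record Green's formula. Let $0\le s<t$, $f\in L^2$, and suppose that $\int\Pi:\nabla\varphi=(f,\varphi)$ for all $\varphi\in V_s$. If $\Pi$ is continuous in $O_s$ and $|\Pi|\le C|x-P_s|^{-1/2}$, then
$$(f,z)=\int_O\Pi:\nabla z+\int_{\Gamma_t\setminus\Gamma_s}\Pi e_1\cdot[z]\qquad\text{for }z\in V_t.\tag{2.4}$$
For piecewise smooth $z$ this follows by cutting off near $P_s$, and the general case follows by density.

### 2.2. Local elliptic estimates

Let $K$ be the plane, a half-plane, a quadrant, or the plane slit along a ray, and put $K_\rho=K\cap\{|x|<\rho\}$. Suppose that $Z=(\nabla v,q)\in L^2(K_1)$ satisfies
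$$\int_{K_1}\Pi_{\mathcal A}(Z):\nabla\varphi=\int_{K_1}f\cdot\varphi,\qquad \mathcal A:\nabla v=0,\tag{2.5}$$
for all $\varphi\in H^1(K_1)$ vanishing near $|x|=1$. Thus $\partial K$ is stress-free. On a half-plane we also allow the no-slip condition. Put $N_s=\|Z\|_{L^2(K_1)}+\|f\|_{L^s(K_1)}$.

**Lemma 2.2.** *Let $\|\mathcal A-I\|_{C^{1/3}(K_1)}$ be small. In the first three cases $\|Z\|_{C^{1/3}(K_{1/2})}\lesssim N_3$. In the slit plane, for $\rho\le1/2$,*
$$\|Z\|_{L^2(K_\rho)}\lesssim\rho^{1/2}\big(\|\nabla v\|_{L^2(K_1)}+\|f\|_{L^2(K_1)}\big).\tag{2.6}$$
*Moreover, there is $Z_0$, homogeneous of degree $-1/2$, with $|Z_0|+|x||\nabla Z_0|\lesssim|x|^{-1/2}N_3$, such that on $K_\rho\setminus K_{\rho/2}$*
$$\sup|Z-Z_0|+\rho^{1/3}|Z-Z_0|_{\dot C^{1/3}}\lesssim\rho^{-1/6}N_3.\tag{2.7}$$

*Proof.* For the plane and the half-plane this is the Schauder estimate for Stokes-type systems; see [17]. It remains valid when $C^{1/3}$ terms are added to the stress and to the divergence, with their norms added to $N_3$.

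Put $\lambda=1$ for the quadrant and $\lambda=1/2$ for the slit plane. With $\mathcal A$ frozen at the vertex and $f=0$, a linear change of variables gives the stress-free Stokes system in a sector. Its opening $\vartheta$ is close to $\pi/2$ in the first case and equals $2\pi$ in the second.

We use the corner expansion for this system [25, 30]. Up to a constant, a velocity of finite energy expands in terms whose degrees $z$ solve $\sin^2(z\vartheta)=z^2\sin^2\vartheta$. In both of our cases the only root with $0<\operatorname{Re}z<\lambda+1/2$ is $\lambda$, and it carries no logarithm. The corresponding solutions are the rigid rotations and the two crack modes, respectively. Let $\mathcal P$ be the space of their pairs $(\nabla v,q)$, and write $|\cdot|_\rho$ for the norm of $L^2(K_\rho)$. For every homogeneous frozen solution $Z'$ in $K_\rho$, the expansion gives $Y\in\mathcal P$ with
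$$|Y|_\rho\lesssim|Z'|_\rho,\qquad |Z'-Y|_{\theta\rho}\lesssim\theta^{\lambda+2/5}|Z'|_\rho\qquad(0<\theta<1),$$
uniformly for $\mathcal A(0)$ near $I$.

In $K_\rho$ write $Z=Z'+Z''$. Here $Z''$ solves the frozen problem with zero velocity on the arc, and with $f$ and the coefficient errors as data. The energy estimate gives
$$|Z''|_\rho\lesssim R(\rho):=\rho^{1/3}|Z|_\rho+\rho|f|_\rho.$$
With $E(\rho)=\min_{Y\in\mathcal P}|Z-Y|_\rho$ we obtain
$$|Z|_{\theta\rho}\lesssim\theta^\lambda|Z|_\rho+R(\rho),\qquad E(\theta\rho)\lesssim\theta^{\lambda+2/5}E(\rho)+R(\rho).$$
Also $\rho|f|_\rho\lesssim\rho^{\lambda+1/3}N$, where $N=N_3$ for the quadrant and $N=N_2$ for the slit plane.

Iterating the first inequality gives $|Z|_\rho\lesssim\rho^{\lambda-1/6}N$. The second then gives $E(\rho)\lesssim\rho^{\lambda+1/6}N$. Hence the minimizers at dyadic radii converge to some $Z_0\in\mathcal P$, and $|Z|_\rho\lesssim\rho^\lambda N$. Using the second inequality again, we find
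$$|Z-Z_0|_\rho\lesssim\rho^{\lambda+1/3}N.$$

We now apply the Schauder estimate to $Z-Z_0$ on dyadic annuli. This bounds the left side of (2.7) by $C\rho^{\lambda-2/3}N_3$, which proves (2.7) and the claim for the quadrant. Finally, testing (2.5) with a field satisfying $\mathcal A:\nabla\varphi=q$ gives $|q|_1\lesssim|\nabla v|_1+|f|_1$. This completes the proof of (2.6). ∎

### 2.3. The edge crack

Let $\Gamma=\{0\}\times[-1,0]$ and $U=\{x_2<0\}\setminus\Gamma$. The following problem is classical in elasticity, where it is solved by the Wiener–Hopf method [24]. We need a pointwise lower bound for its solution.

**Lemma 2.3.** *Suppose that $\nabla W,q\in L^2(U)$, $\operatorname{div}W=0$, and*
$$\int_US(q,W):\nabla\varphi=-4\int_\Gamma[\varphi_1]\tag{2.8}$$
*for all $\varphi\in H^1(U)$ with bounded support. Then $b(s)=\frac12\partial_2[W_1](0,-s)$ satisfies $b(s)\ge c_0(1-s)^{-1/2}$ on $(0,1)$, where $c_0>0$ is absolute.*

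*Proof. Step 1: the integral equation.* In the plane, functions with bounded support are dense for the Dirichlet seminorm. Testing the difference of two solutions with itself shows that $(\nabla W,q)$ is unique, and therefore symmetric in $x_1$. The pair $(W+(x_1,-x_2),\,q-2)$ is stress-free. By Lemma 2.2, $b$ is continuous on $[0,1)$ and $|b|\lesssim(1-s)^{-1/2}$.

The traction $Se_1$ equals $4e_1$ on both faces, so $S$ is divergence-free across $\Gamma$. Thus $-S=\operatorname{cof}\nabla^2\Theta$ for an Airy function $\Theta\in\dot H^2_0(\{x_2<0\})$. We have $\Delta\Theta=-2q$ and $\partial_2\Theta(0,-r)=4r$ for $0<r<1$.

Let $\omega=\operatorname{curl}W$. Off the slit, $\nabla q=\nabla^\perp\omega$. On the slit $[q]=0$ by symmetry, and $[\omega]=-4b$ because the shear stress vanishes. Therefore $\Delta^2\Theta=-8\,\partial_2(b\,\delta_\Gamma)$. Boggio's Green function of the clamped half-plane [16] is
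$$\frac1{16\pi}\Big(|x-x'|^2\log\frac{|x-x'|^2}{|x-\bar x'|^2}+4x_2x_2'\Big),\qquad \bar x'=(x_1',-x_2').$$
On the axis, at depths $r$ and $s$, its derivative $\partial_{x_2}\partial_{x_2'}$ equals $(g_0-g_1)/4\pi$, where
$$g_0(r,s)=\log\frac{r+s}{|r-s|},\qquad g_1(r,s)=\frac{2rs}{(r+s)^2}.$$
Hence
$$\int_0^1(g_0-g_1)(r,s)\,b(s)\,ds=2\pi r=\int_0^1g_0(r,s)\,b_0(s)\,ds,\qquad b_0(s)=\frac{2s}{\sqrt{1-s^2}}.\tag{2.9}$$

*Step 2: positivity.* Both kernels are functions of $\zeta=\log(r/s)$. Their Fourier transforms are $\frac\pi k\tanh\frac{\pi k}2$ and $2\pi k/\sinh\pi k$. It follows that
$$g_1=g_0*\mu,\qquad \mu=\pi^{-2}\operatorname{sech}^2*\operatorname{sech}^2>0,\qquad \int\mu=\frac4{\pi^2},\qquad \int\mu(\zeta)e^\zeta d\zeta=1.$$
Extend $b$ by zero and put $Mb(s)=\int\mu(\zeta)e^\zeta b(se^\zeta)\,d\zeta$ for $s>0$. The operator $M$ is positive and multiplies mass by $4/\pi^2$. The $g_1$-potential of $b$ is the $g_0$-potential of $Mb$.

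Now $g_0$ is the Green function of the right half-plane, restricted to the positive axis. Let $\operatorname{Bal}$ denote balayage onto $(0,1]$ in that half-plane [2]. It is linear and positive, does not increase mass, fixes measures carried by $(0,1]$, and preserves potentials there. By (2.9), the measure $b-b_0-\operatorname{Bal}Mb$ has zero potential on $(0,1]$. It is carried by that set and has finite energy, so
$$b=b_0+\operatorname{Bal}Mb.$$
The negative part therefore satisfies $\int b^-\le4\pi^{-2}\int b^-$. Thus $b\ge0$, and then $b\ge b_0+Mb$ on $(0,1)$. This proves the claim away from $s=0$.

*Step 3: the mouth.* Consider the random walk whose steps have density $\mu(\zeta)e^\zeta$. Start it at $\zeta_0<-2$ and stop it when it enters $[-2,\infty)$. Since $b\ge Mb$, the function $b(e^\zeta)$ is a nonnegative supermartingale along the walk. The steps have positive mean, so the walk stops almost surely. Their density is comparable to $(1+\zeta)e^{-\zeta}$ for $\zeta\ge0$, so the walk stops in $[-2,-1]$ with probability bounded below. Hence $b(e^{\zeta_0})\gtrsim b_0(e^{-2})$. ∎

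### 2.4. The $\mathcal A$-Stokes problem on the slit domain

We set $B=\mathcal A-\mathcal A^*$ and $\varrho=\varrho(x,t)=\min\{|x-P_t|/\ell,1\}$.

**Proposition 2.4.** *Let $0<t\le T$, and let $(w,\varpi)\in V_t\times L^2$ solve (1.4) with given $\mathcal A$ and $g$ such that*
$$\|\mathcal A-I\|_{C^{1/3}(O_t)}\le\varepsilon_0,\qquad \|B\|_2\le t^2,\qquad \|g\|_3\le t.\tag{2.10}$$
*Then*
$$\|(\nabla w,\varpi)\|_3\lesssim t,\qquad |Z|\lesssim\varrho^{-1/2},\tag{2.11}$$
$$|Z(x)-Z(x')|\lesssim\big(d_t(x,x')/\ell\big)^{1/3}\big(\varrho(x)^{-5/6}+\varrho(x')^{-5/6}\big),\tag{2.12}$$
$$\partial_2[w_1]\gtrsim\varrho^{-1/2}\quad\text{on }\Gamma_t.\tag{2.13}$$

*Proof.* Let $\bar Z=(\nabla\bar v,\bar q)$ solve (1.4) with the same force, but with $V_0$ and $\mathcal A^*$ in place of $V_t$ and $\mathcal A$. This is the Stokes problem in the smooth domain of the regular solution. The $W^{2,3}$ estimate gives $\|\bar Z-Z^*\|_\infty\lesssim t$. By (2.4), for $\varphi\in V_t$,
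$$\int\Pi_{\mathcal A}(Z-\bar Z):\nabla\varphi=\int(\Pi_{\mathcal A^*}-\Pi_{\mathcal A})(\bar Z):\nabla\varphi+\int_{\Gamma_t}\Pi_{\mathcal A^*}(\bar Z)e_1\cdot[\varphi].\tag{2.14}$$
Also $\mathcal A:\nabla(v-\bar v)=-B:\nabla\bar v$. Lemma 2.1 and the energy estimate give
$$\|Z-\bar Z\|_2\lesssim\|B\|_2+\ell\lesssim\ell.\tag{2.15}$$

Cover $O_t$ by neighborhoods of size comparable to $\ell$ that are modeled on the four cones of Section 2.2. The two quadrants occur at the mouth of the slit. Rotating, and flattening the top by a shear, preserves the form (2.5). By (2.15), each neighborhood has $N_3\lesssim1$ after rescaling. Lemma 2.2 now gives $|Z|\lesssim\varrho^{-1/2}$, and it gives (2.12) when $d_t(x,x')$ is small compared with $\ell\varrho(x)$. For the other pairs, (2.12) follows from the bound on $|Z|$. Furthermore,
$$\|Z-\bar Z\|_3^3\lesssim\int_{D_\ell}\varrho^{-3/2}+\|Z-\bar Z\|_2^2\lesssim t^4,$$
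which completes (2.11).

To prove (2.13), take any sequence of such problems with $t\to0$ and $\|\mathcal A-I\|_\infty\to0$. By (2.15), the functions $(Z-\bar Z)(\ell\,\cdot)$ are bounded in $L^2$. At the origin and at time zero, the stress-free condition and incompressibility give $\Pi^*e_1=-4\kappa e_1$. Hence, by (2.14), every weak limit is $\kappa(\nabla W,q)$, where $(W,q)$ solves (2.8).

By Lemma 2.2, the functions $s\mapsto(1-s)^{1/2}\partial_2[w_1](0,-\ell s)$ are bounded in $C^{1/3}([0,1])$. Since $[w]=[v-\bar v]$, they converge uniformly to $2\kappa(1-s)^{1/2}b(s)\ge2\kappa c_0$. Thus (2.13) holds with constant $\kappa c_0$ once $T$ and $\varepsilon_0$ are small. ∎

## 3. Solvability of the $h$-problem

For $h>0$ let $\partial^hw(t)=(w(t)-w(t-h))/h$. In the *$h$-problem* we set $w=\varpi=0$ for $t\le h$. For $t>h$ we require (1.4) with
$$g=\partial^hw,\qquad \mathcal A=\mathcal A^*+B,\qquad B(t)=\operatorname{cof}\int_0^{t-h}\nabla w\,ds.\tag{3.1}$$
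Recall that the cofactor map is linear in two dimensions.

**Theorem 3.1.** *There are $T>0$ and $C_1\ge1$, independent of $h$ and $c$, such that the $h$-problem has a solution up to time $T$. For $h<t\le T$ it satisfies (2.10), and*
$$\|\nabla w(t)-\nabla w(t-\tau)\|_2\le C_1t^{5/4}\min\{\tau,t\}^{1/4}\qquad\text{for }\tau\in h\mathbb N.\tag{3.2}$$
*In particular $\|\nabla w(t)\|_2\le C_1t^{3/2}$.*

We argue by induction over intervals of length $h$. For the rest of this section we fix $t\in(h,T]$ and assume the theorem up to time $t-h$. Proposition 2.4 then applies at these earlier times. The implicit constants below do not depend on $C_1$. We choose $C_1$ first and $T$ afterwards.

### 3.1. Coefficient estimates

**Lemma 3.2.** *For $0\le\tau\le t$,*
$$\|\mathcal A(t)-I\|_\infty\lesssim t,\qquad \|\mathcal A(t)-I\|_{C^{1/3}(O_t)}\lesssim t^{1/3},\qquad \|B(t)\|_2\lesssim C_1t^{5/2},\tag{3.3}$$
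$$\|B(t)-B(t-\tau)\|_3\lesssim t\tau,\qquad \|\mathcal A(t)-\mathcal A(t-\tau)\|_6\lesssim t^{1/4}\tau^{3/4}.\tag{3.4}$$

*Proof.* Define $s_x$ by $|x|=cs_x^2$. Then $|x-P_s|\ge cs|s-s_x|$, so $1/\varrho(x,s)\le1+s/|s-s_x|$. For any interval $J\subset(0,t)$ it follows that
$$\int_J\varrho^{-1/2}ds\lesssim(t|J|)^{1/2},\qquad \int_0^ts^{-2/3}\varrho^{-5/6}ds\lesssim t^{1/3}.$$
We integrate (2.11), (2.12) and the bound on $\|\nabla w\|_2$ in time, using $d_s\le d_t$. This gives (3.3), the first part of (3.4), and $\|B(t)-B(t-\tau)\|_\infty\lesssim(t\tau)^{1/2}$. Interpolation between $L^3$ and $L^\infty$ gives the rest. ∎

For small $T$, the first two conditions in (2.10) therefore hold at time $t$. By Lemma 2.1 and the Lax–Milgram theorem, (1.4) and (3.1) determine $(w(t),\varpi(t))$ uniquely. The solution is measurable in $t$, because the data are measurable and the spaces $V_t$ are monotone. It remains to prove $\|\partial^hw(t)\|_3\le t$ and (3.2).

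### 3.2. Forcing estimates

A superscript $k$ denotes evaluation at $t^k=t-kh$, and we write $\tau=kh$. If $k\ge1$ and $t^k\le h$, then $\tau\ge t/2$. We freeze the coefficients at time $t$ by setting
$$\mathcal X=\{z\in V_t:\mathcal A^0:\nabla z=0\},\qquad \langle w,z\rangle=\frac12\int\mathbb D_{\mathcal A^0}w:\mathbb D_{\mathcal A^0}z.$$
The earlier values of $w$ solve the frozen problem with the forcing terms
$$G^k=\mathcal A^0:\nabla w^k,\qquad R^k(z)=(\partial^hw^k,z)+\langle w^k,z\rangle\quad(z\in\mathcal X).$$
Let $\delta=\ell(t)-\ell(t^k)$ if $t^k>h$, and $\delta=0$ otherwise. Then $\delta\lesssim t\min\{\tau,t\}$.

**Lemma 3.3.** *For $k\ge1$ and $z\in\mathcal X$,*
$$\|G^k-G^0\|_2\lesssim t^{5/4}\tau^{3/4},\tag{3.5}$$
$$|(R^k-R^0)(z)|\lesssim t^{5/4}\tau^{3/4}\|\nabla z\|_2+(\ell\delta)^{1/2}\|\nabla z\|_{L^2(D_{2\delta})},\tag{3.6}$$
$$\|G^1-G^0\|_{6/5}\lesssim C_1t^{3/2}h,\qquad \|G^k-G^0-k(G^1-G^0)\|_{6/5}\lesssim C_1(t\tau)^{5/4}.\tag{3.7}$$

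*Proof.* Suppose first that $t^k>h$, and put $F=(\Pi_{\mathcal A}-\Pi_{\mathcal A^*})(Z^*)$. Applying (2.4) to $v^k$ and to $v^*$ gives
$$\begin{aligned}R^k(z)={}&\int(\Pi_{\mathcal A^k}-\Pi_{\mathcal A^0})(\nabla w^k,\varpi^k):\nabla z+\int F^k:\nabla z\\&-\int_{\Gamma_t}\Pi^*(t^k)e_1\cdot[z]+\int_{\Gamma_t\setminus\Gamma_{t^k}}\Pi_{\mathcal A^k}(Z^k)e_1\cdot[z].\end{aligned}$$
For $k=0$ the first and last terms vanish, so no bound on $w(t)$ is needed.

By (3.4) and (2.11), the first term is at most $Ct^{5/4}\tau^{3/4}\|\nabla z\|_2$. By (3.4) and (2.2), the second and third terms differ from their values at $k=0$ by at most $Ct\tau\|\nabla z\|_2$. In the last term the stress is $O((\ell/|x-P_{t^k}|)^{1/2})$ on a segment of length $\delta$, so its $L^{3/2}$ norm there is $O(\ell^{1/2}\delta^{1/6})$. Together with (2.2), this proves (3.6).

The divergence constraint gives $\mathcal A^k:\nabla w^k=-B^k:\nabla v^*(t^k)$. Hence
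$$G^k-G^0=(\mathcal A^0-\mathcal A^k):\nabla w^k+(B:\nabla v^*)\big|_{t^k}^{t}=\int_{t^k}^t\gamma(s,t^k)\,ds,$$
where
$$\gamma(s,s')=\partial_s\mathcal A(s):\nabla w(s')+\partial_s(B:\nabla v^*)(s),\qquad \partial_sB(s)=\operatorname{cof}\nabla w(s-h).$$
The first expression and (3.4) give (3.5).

The function $\gamma$ involves $w$ only at times up to $t-h$. In each product we estimate one factor in $L^2$ by (3.2) and the other in $L^3$ by (2.11). This shows that $\|\gamma\|_{6/5}\lesssim C_1t^{3/2}$. It also shows that $\gamma$ changes by $O(C_1t^{5/4}\tau^{1/4})$ in $L^{6/5}$ when $s$ and $s'$ are shifted by multiples of $h$ not exceeding $\tau$. Comparing each of the $k$ subintervals of length $h$ with $(t^1,t)$ gives (3.7).

Suppose now that $t^k\le h$. Then $G^k=0$ and $R^k=0$, while
$$\|G^0\|_2\lesssim\min\{t^2,C_1t^{5/2}\},\qquad |R^0(z)|\lesssim t^2\|\nabla z\|_2.$$
If already $t^1\le h$, then $B(t)=0$ and $G^0=G^1=0$. All the claims follow because $\tau\ge t/2$. ∎

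### 3.3. The $h$-independent estimates

Let $\mathcal B$ be the map (2.3) for $\mathcal A^0$, and put $\beta^k=\mathcal BG^k$. Then $w^k-\beta^k\in\mathcal X$.

**Proposition 3.4.** *We have $\|\partial^hw(t)\|_3\lesssim C_1t^{5/4}$.*

*Proof.* Let $\mathcal Y$ be the closure of $\mathcal X$ in $L^2$. Let $L$ be the self-adjoint operator on $\mathcal Y$ defined by the form $\langle\cdot,\cdot\rangle$. By (2.1), its spectrum has a uniform positive lower bound. Set
$$e=(\beta^0-\beta^1)/h,\qquad \hat w^k=w^k-\beta^0+\tau e.$$
Then $\hat w^0,\hat w^1\in\mathcal X$ and $\partial^h\hat w^k=\partial^hw^k-e$. By (3.7) and (2.3), $\|e\|_3\lesssim C_1t^{3/2}$. For $z$ in the domain of $L$,
$$\Lambda^k(z):=(\partial^h\hat w^k,z)+(\hat w^k,Lz)=R^k(z)-\langle\beta^k,z\rangle-(e,z)+(\beta^k-\beta^0+\tau e,Lz).\tag{3.8}$$

Let $E_j=(1+hL)^{-j}$. For $\zeta\in\mathcal Y$, a telescoping sum gives $(\hat w^j,\zeta)=h\sum_{k\ge j}\Lambda^k(E_{k-j+1}\zeta)$. The series converges because $\hat w^k$ grows linearly and $E_k$ decays exponentially. We subtract the cases $j=0$ and $j=1$ and use $h\sum_{k\ge1}LE_{k+1}=E_1$. This gives
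$$(\partial^h\hat w^0,\zeta)=h\sum_{k\ge1}(\Lambda^0-\Lambda^k)(LE_{k+1}\zeta).\tag{3.9}$$

Let $z$ lie in the spectral subspace of $L$ for $[\lambda,2\lambda)$. Then $\|\nabla z\|_2\lesssim\lambda^{1/2}\|z\|_2$. Together with a pressure, $z$ solves (2.5) near $P_t$ with $f=-Lz$. We apply (2.6) at the scale $\rho=\min\{\ell/2,\lambda^{-1/2}\}$ and find
$$\|\nabla z\|_{L^2(D_{2\delta})}\lesssim(\delta/\rho)^{1/2}\lambda^{1/2}\|z\|_2.$$
This bound is trivial if $4\delta\ge\rho$. The last term of (3.6) is therefore at most $C(\delta\lambda^{1/2}+t\delta\lambda^{3/4})\|z\|_2$. The last term of (3.8) vanishes for $k=0,1$, and otherwise it is controlled by (3.7). Altogether,
$$|(\Lambda^k-\Lambda^0)(z)|\lesssim C_1t^{5/4}\lambda^{-1/4}\Big((\tau\lambda)^{3/4}+\tau\lambda+\mathbf 1_{k\ge2}(\tau\lambda)^{5/4}\Big)\|z\|_2.$$

For fixed $a>0$, the sum $\sum_{k\ge a}m(km)^a(1+m)^{-k-1}$ is bounded uniformly in $m>0$. We use this in (3.9) with $m=h\lambda$. It follows that the spectral projection of $\partial^h\hat w^0$ onto $[\lambda,2\lambda)$ has $L^2$ norm $O(C_1t^{5/4}\lambda^{-1/4})$. By (2.1), its $L^3$ norm is $O(C_1t^{5/4}\lambda^{-1/12})$. Summing over dyadic $\lambda$ proves the proposition. ∎

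*Proof of Theorem 3.1.* For $T$ small in terms of $C_1$, Proposition 3.4 gives $\|\partial^hw(t)\|_3\le t$. Thus (2.10) holds at time $t$.

Since $w^k=0$ for $t^k\le h$, it suffices to prove (3.2) for $\tau\le t$. Put $z=(w^0-\beta^0)-(w^k-\beta^k)\in\mathcal X$. Then
$$\langle z,z\rangle=(R^0-R^k)(z)-\langle\beta^0-\beta^k,z\rangle-(\partial^hw^0-\partial^hw^k,z).$$
By (3.5) and (3.6), the first two terms are at most $Ct^{3/2}\tau^{1/2}\|\nabla z\|_2$. Also $\|z\|_2\lesssim t\tau+t^{5/4}\tau^{3/4}$, so the third term is at most $Ct^{5/2}\tau^{1/2}$. Hence
$$\|\nabla(w^0-w^k)\|_2\le Ct^{5/4}\tau^{1/4},$$
with $C$ independent of $C_1$. We take $C_1=\max\{C,1\}$, which closes the induction. ∎

## 4. Non-uniqueness theory

### 4.1. The limit as $h\to0$

By Theorem 3.1 and (2.11), a subsequence of $(w,\nabla w,\varpi,\partial^hw)$ converges weak-$*$ in $L^\infty(0,T;L^3)$. By Lemma 3.2 and the Arzelà–Ascoli theorem, we may assume that $\mathcal A$ converges uniformly.

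For given $\mathcal A$, the system (1.4) is linear. We can therefore pass to the limit against bounded measurable test functions with $\varphi(t)\in V_t$. Projecting a countable dense subset of $V_T$ onto $V_t$ shows that the limit solves (1.4)–(1.5) for a.e. $t$.

The bounds (2.10) and (3.3) persist in the limit. Hence $w$ is Lipschitz in time with values in $L^3$, $w(0)=0$, and Proposition 2.4 applies at a.e. time. Finally $\partial_t\det\nabla X=\mathcal A:\nabla v=0$, so
$$\det\nabla X=1,\qquad |\nabla X-I|\lesssim t,\qquad \nabla X(t)\in C^{1/3}(O_t).\tag{4.1}$$

### 4.2. The geometry of the free surface

Let $\overline{O}_t$ be the closure of $O_t$ with the two faces of the slit counted separately.

**Lemma 4.1.** *At the point of $\Gamma_t$ at distance $r$ from $P_t$,*
$$\partial_2[X_1]\asymp r^{1/2},\qquad [X_1]\asymp r^{3/2},\qquad |[X]|\lesssim[X_1].\tag{4.2}$$
*Moreover, $X(t)$ is injective on $\overline O_t$.*

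*Proof.* Write the point as $(0,-cs_0^2)$, so that $r=c(t^2-s_0^2)$. For $s<s_0$ the jump of $w(s)$ vanishes near this point. For $s>s_0$, (2.11) and (2.13) give
$$|\partial_2[w]|\lesssim\partial_2[w_1]\asymp\frac{s}{(s^2-s_0^2)^{1/2}}.$$
The integral of the right side over $(s_0,t)$ is $(r/c)^{1/2}$. Since $[X]=0$ at $P_t$, we obtain (4.2).

Suppose that $X(x)=X(x')$. Then $|x-x'|\lesssim t$. Join the two points by a path of length $O(|x-x'|)$ that crosses the slit at most once, such as a segment in flattened coordinates. If there is no crossing, (4.1) gives $x=x'$.

Otherwise we may assume that $x_1\ge0\ge x_1'$ and that the crossing point $z$ differs from $P_t$. Then
$$0=x-x'+[X](z)+O(t|x-x'|).$$
The first component gives $[X_1](z)\lesssim t|x-x'|$. By (4.2) the same bound holds for $|[X](z)|$. For small $t$ this forces $|x-x'|=0$ and $[X_1](z)=0$, contradicting (4.2). ∎

### 4.3. The proof of Theorem 1.2

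Set $\Omega(t)=X(O_t,t)$, $u=v\circ X^{-1}$ and $p=(q^*+\varpi)\circ X^{-1}$. By Lemma 4.1, $X(t)$ embeds a closed annulus and fixes $\Sigma_b$. Thus $\Sigma(t)$ is a Jordan curve.

By (2.11), $v$ is bounded in $C^{1/2}(O_t)$. It is also Lipschitz in time with values in $L^3$, so it is jointly continuous. It takes equal values at points with the same image under $X(t)$, and therefore $u\in C(\overline Q)$. A segment in $\Omega(t)$ pulls back to a path in $O_t$ of comparable length, which gives (1.2). The $L^3$ bounds follow from (2.10), (2.11) and $\partial_tu+u\cdot\nabla u=\partial_tv\circ X^{-1}$.

Since $\det\nabla X=1$, a change of variables turns (1.4) into (1.3). Differentiating $\int_O\phi(X,t)\,dx$ for smooth $\phi$ gives condition (iii) of Definition 1.1. Taking $\varphi=v$ in (1.4) shows that (1.6) is constant.

The surface is the union of the $C^{1,1/3}$ images of the top and of the two faces. By (4.1), the faces meet the top at nearly right angles. They are tangent to each other at $X(P_t,t)$, and their endpoints are at distance $\ell(1+O(t))$. This proves the second assertion.

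In the symmetric case the $h$-problem preserves symmetry, because each step is uniquely solvable. On the right face we then have $X_1=[X_1]/2$. By (4.1) and (4.2),
$$X_1\asymp r^{3/2},\qquad \partial_2X_1\asymp r^{1/2},\qquad \partial_2X_2\asymp1.$$
The image of this face is thus a graph with slope comparable to $y_1^{-1/3}$. The image of the top continues it as a graph with bounded slope. This proves the third assertion. ∎

## 5. Uniqueness theory

In this section the hypotheses of Theorem 1.3 are in force, and we may assume that $\alpha<1$. We use Eulerian coordinates. All integrals and norms are over the rough domain $\Omega=\Omega(t)$ unless indicated otherwise.

### 5.1. Preliminaries

We extend $p^*$ and the stream function of $u^*$ above the regular surface. Then $u^*$ is divergence-free on $\Omega$, and we put $w=u-u^*$ and $S^*=S(p^*,u^*)$.

Choose a smooth cutoff $\chi(y_2)$ that vanishes near the bottom and equals one above a level lying below both surfaces. Let $\phi=\chi\,(\eta^*-y_2)$. The boundary conditions of the regular solution imply that, above this level,
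$$(\partial_t+u^*\cdot\nabla)\phi=m\phi,\qquad S^*=a\,\nabla^\perp\phi\otimes\nabla^\perp\phi+\phi S',\tag{5.1}$$
where $m,a,S'$ are $C^2$ and $S'$ is symmetric.

Let $\xi$ be the harmonic function in $\Omega$ with $\psi:=\phi-\xi\in H^1_0(\Omega)$. We measure the distance between the surfaces by
$$\mathcal N(t)=\int_\Omega|\nabla\xi|^2.$$
Then $\mathcal N(0)=0$, and integration along vertical lines gives
$$\|\xi\|_2^2+\|\eta-\eta^*\|_{L^2(\mathbb T)}^2\lesssim\mathcal N\lesssim1.\tag{5.2}$$

The next lemma uses the translation argument of Savaré [26]. Its constants depend on $\eta$ only through its $C^\alpha$ norm and its lower bound.

**Lemma 5.1.** *With $\mathfrak d=\eta(y_1)-y_2$, we have for all $\delta>0$*
$$\int_{\{\mathfrak d<\delta\}}|\nabla\xi|^2\lesssim\delta,\qquad |\nabla\xi|^2\lesssim\mathfrak d^{-2/\alpha}\min\{\mathfrak d,\mathcal N\},\qquad \|\nabla\xi\|_3\lesssim1.\tag{5.3}$$

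*Proof.* The function $\psi$ minimizes $J(\psi)=\int\frac12|\nabla\psi|^2-\nabla\phi\cdot\nabla\psi$ over $H^1_0$. Extend it by zero, and for small $\delta$ let $\psi^\delta(y)=\psi(y_1,y_2+\delta\chi(y_2))$. This function belongs to $H^1_0$ and vanishes on $\{\mathfrak d<\delta\}$. A change of variables gives
$$\tfrac12\|\nabla(\psi^\delta-\psi)\|_2^2=J(\psi^\delta)-J(\psi)\lesssim\delta,$$
which proves the first estimate.

The second follows from the mean value inequality on discs of radius comparable to $\mathfrak d^{1/\alpha}$, after odd reflection of $\xi$ across the bottom. Together the two estimates give
$$\int_{\{\delta<\mathfrak d<2\delta\}}|\nabla\xi|^3\lesssim\delta^{3/2-1/\alpha}.$$
This is summable over dyadic $\delta$ because $\alpha>2/3$. ∎

### 5.2. Evolution of the distance between the surfaces

Let $\mathcal T=|\nabla\xi|^2I-2\nabla\xi\otimes\nabla\xi$. This tensor is symmetric, trace-free and divergence-free.

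**Proposition 5.2.** *For $0\le t\le T$,*
$$\mathcal N(t)=\int_0^t\!\!\int_\Omega\Big(\mathcal T:\nabla u+2\nabla\xi\cdot\nabla(w\cdot\nabla\phi+m\xi)\Big).\tag{5.4}$$

*Proof.* Let $\Psi=\int_{-1}^{y_2}u_1$, so that $\partial_1\Psi=-u_2$, and put $F(y_1)=\Psi(y_1,\eta(y_1))$. Condition (iii) of Definition 1.1 gives $\partial_t\eta+\partial_1F=0$.

Let $j_\varepsilon$ be a standard mollifier in $y_1$. For a large constant $M$, put $\eta_\varepsilon=j_\varepsilon*\eta-M\varepsilon^\alpha$. This function is smooth in $y_1$ and $C^1$ in time. Its graph $\Sigma_\varepsilon$ bounds a domain $\Omega_\varepsilon\subset\Omega$.

Fix $y\in\Sigma_\varepsilon$ and let $|y_1'-y_1|\le\varepsilon$. We go from $y$ to $(y_1',\eta(y_1'))$ first horizontally and then vertically. This path stays in $\Omega$ and has length $O(\varepsilon^\alpha)$. By (1.2),
$$F(y_1')=\Psi(y)-u_2(y)(y_1'-y_1)+u_1(y)(\eta(y_1')-y_2)+O(\varepsilon^{3\alpha/2}).$$
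Convolving with $j_\varepsilon'$ gives, on $\Sigma_\varepsilon$,
$$r_\varepsilon:=\partial_t\eta_\varepsilon+u_1\partial_1\eta_\varepsilon-u_2=O(\varepsilon^{3\alpha/2-1}).\tag{5.5}$$

Define $\xi_\varepsilon,\psi_\varepsilon,\mathcal T_\varepsilon,\mathcal N_\varepsilon$ on $\Omega_\varepsilon$ as above. The normal velocity of $\Sigma_\varepsilon$ is $\mathcal V=u\cdot\nu+r_\varepsilon\nu_2$. On this curve $\partial_t\xi_\varepsilon=\partial_t\phi+\mathcal V\partial_\nu\psi_\varepsilon$, and $\nabla\psi_\varepsilon$ is normal. Therefore
$$\begin{aligned}\frac{d\mathcal N_\varepsilon}{dt}&=\int_{\Sigma_\varepsilon}\big(|\nabla\xi_\varepsilon|^2\mathcal V+2\partial_\nu\xi_\varepsilon\,\partial_t\xi_\varepsilon\big)\\&=\int_{\Sigma_\varepsilon}\big(\mathcal T_\varepsilon\nu\cdot u+2\partial_\nu\xi_\varepsilon\,(\partial_t+u\cdot\nabla)\phi\big)+\int_{\mathbb T}\big(|\nabla\xi_\varepsilon|^2+2\partial_\nu\xi_\varepsilon\partial_\nu\psi_\varepsilon\big)r_\varepsilon\,dy_1.\end{aligned}$$

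Lemma 5.1 holds uniformly on the domains $\Omega_\varepsilon$. Letting $\delta\to0$ in its first estimate gives $\int_{\mathbb T}|\nabla\xi_\varepsilon(y_1,\eta_\varepsilon)|^2dy_1\lesssim1$. By (5.5), the last integral above tends to zero uniformly in $t$.

By (5.1), $(\partial_t+u\cdot\nabla)\phi=w\cdot\nabla\phi+m\xi_\varepsilon$ on $\Sigma_\varepsilon$. The divergence theorem then turns the other integral into the inner integral of (5.4), taken over $\Omega_\varepsilon$ and with $\xi_\varepsilon$ in place of $\xi$.

The domains $\Omega_\varepsilon$ exhaust $\Omega$ from inside, so $\psi_\varepsilon\to\psi$ in $H^1_0(\Omega)$. By (5.3), $\mathbf 1_{\Omega_\varepsilon}\mathcal T_\varepsilon\rightharpoonup\mathcal T$ in $L^{3/2}$. Since $\nabla u$ is bounded in $L^3$, dominated convergence in time gives (5.4). ∎

### 5.3. Estimates of the nonlinear terms

Hölder's inequality does not bound the first term of (5.4) by a multiple of $\mathcal N$. We use the momentum equation instead.

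**Lemma 5.3.** *For a.e. $t$, $\big|\int\mathcal T:\nabla u\big|\lesssim\mathcal N$.*

*Proof.* The rows of a symmetric, trace-free, divergence-free planar tensor are curl-free. Hence $\mathcal T=\nabla\Phi$ on the periodic extension of $\Omega$, and we normalize $\Phi(0,-1)=0$. Let $k$ be the mean of $(\partial_2\xi)^2$ over $\Sigma_b$. Then $\varphi=\chi\,(\Phi-ky_1e_1)$ is periodic and vanishes near the bottom. By (5.3), $|\nabla\varphi-\mathcal T|\lesssim\mathcal N$ everywhere.

Integration along vertical lines gives
$$\int_{\{\mathfrak d<\delta\}}|\varphi|\lesssim\delta\mathcal N,\qquad |\varphi|\lesssim\mathfrak d^{1-2/\alpha}\mathcal N.$$
Summing over dyadic layers, we find $\int|\varphi|^{3/2}\lesssim\mathcal N^{3/2}\sum\delta^{3/2-1/\alpha}$. Thus $\|\varphi\|_{3/2}\lesssim\mathcal N$.

We have $\nabla\varphi\in L^{3/2}$ and $S(p,u)\in L^3$. Approximating $\varphi$ by its upward translates, we may therefore use it in (1.3). Since $S(p,u):\mathcal T=-2\mathcal T:\nabla u$, we obtain
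$$\Big|\int\mathcal T:\nabla u\Big|\lesssim\mathcal N\|S(p,u)\|_1+\|\partial_tu+u\cdot\nabla u+e_2\|_3\|\varphi\|_{3/2}\lesssim\mathcal N.\qquad∎$$

The next lemma is our substitute for Korn's inequality. Let $\omega=\operatorname{curl}w$ and $\mathcal W=\|w\|_2+\|\mathbb Dw\|_2$.

**Lemma 5.4.** *For any fixed $C^2$ function $a$, $\big|\int a\,\omega\{\xi,\phi\}\big|\lesssim\mathcal N^{1/2}\mathcal W$.*

*Proof. Step 1: truncation.* Let $d=\operatorname{dist}(\cdot,\partial\Omega)$. The disc of radius $3d(y)$ about $y\in\Omega$ contains a vertical segment of length $d(y)$ outside $\Omega$, on which $\psi$ vanishes. We apply Poincaré's inequality on this disc, and the mean value inequality with $|\Delta\psi|\lesssim1$. This gives a pointwise Hardy inequality, as in [23]:
$$|\psi|\le C_2\,d\,\big(1+\mathcal M(\mathbf 1_\Omega|\nabla\xi|)\big),$$
where $\mathcal M$ is the maximal function. By the maximal theorem, the set $\{|\psi|>2C_2d\}$ has measure $O(\mathcal N)$.

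Let $\tilde\psi$ be the truncation of $\psi$ at the levels $\pm2C_2d$. Put $\tilde\xi=\phi-\tilde\psi$ and $\theta=\xi-\tilde\xi\in H^1_0$. Where the truncation is active, $\nabla\tilde\xi$ is bounded. Hence
$$|\tilde\psi|\lesssim d,\qquad \|\nabla\tilde\xi\|_2+\|\theta\|_{H^1}\lesssim\mathcal N^{1/2}.$$

*Step 2: the part with zero boundary values.* We have $a\{\theta,\phi\}=\operatorname{curl}(a\theta\nabla\phi)-\theta\{a,\phi\}$. Since $\operatorname{div}w=0$, for $Y,f\in H^1_0$ we have
$$\int\omega\operatorname{curl}Y=\int\mathbb Dw:\nabla Y,\qquad \int\omega f=-\int w\cdot\nabla^\perp f.$$
It follows that $\big|\int a\,\omega\{\theta,\phi\}\big|\lesssim\mathcal N^{1/2}\mathcal W$.

*Step 3: the truncated part.* Let $\{\chi_j\}$ be a Whitney partition of unity on $\Omega$, and put $\bar\omega=\sum_j\chi_j\int\omega\chi_j/\int\chi_j$. Korn's inequality on each Whitney disc, and an integration by parts in each average, give
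$$\|\omega-\bar\omega\|_2+\|d\,\nabla\bar\omega\|_2+\|d\,\bar\omega\|_2\lesssim\mathcal W.$$
The first term controls $\int a(\omega-\bar\omega)\{\tilde\xi,\phi\}$. For the remainder we use $\{\tilde\xi,\phi\}=\{\tilde\xi,\tilde\psi\}$ and integrate by parts:
$$\Big|\int a\bar\omega\{\tilde\xi,\phi\}\Big|=\Big|\int\tilde\psi\{a\bar\omega,\tilde\xi\}\Big|\lesssim\|d\,\nabla(a\bar\omega)\|_2\|\nabla\tilde\xi\|_2\lesssim\mathcal N^{1/2}\mathcal W.$$
To justify the integration by parts, cut off at distance $\delta$ from $\partial\Omega$. The error is at most $C\int_{\{d<\delta\}}|\bar\omega||\nabla\tilde\xi|$, which tends to zero because $\bar\omega\in L^2$. ∎

### 5.4. The proof of Theorem 1.3

For vectors $b$ and $b'$ we have
$$b\cdot(\nabla w)b'=\tfrac12\,b\cdot(\mathbb Dw)b'+\tfrac12\,\omega\,(b'_1b_2-b'_2b_1).\tag{5.6}$$
We use this in (5.4) with $b=\nabla\phi$ and $b'=\nabla\xi$. Lemmas 5.3 and 5.4 give
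$$\frac{d\mathcal N}{dt}\lesssim\mathcal N+\mathcal N^{1/2}\mathcal W.\tag{5.7}$$

Let $\mathcal E=\partial_tu^*+u^*\cdot\nabla u^*+\operatorname{div}S^*+e_2$. This field is Lipschitz and vanishes below the regular surface, so $\|\mathcal E\|_2^2\lesssim\mathcal N$ by (5.2). Smooth functions are dense in $W^{1,1}(Q)$, so condition (iii) of Definition 1.1 may be tested with $|w|^2$. Combining this with (1.3) for $\varphi=w$, we get
$$\frac12\frac d{dt}\|w\|_2^2+\frac12\|\mathbb Dw\|_2^2=\int\operatorname{div}(S^*w)-\int(\mathcal E+w\cdot\nabla u^*)\cdot w.\tag{5.8}$$

Since $w=0$ on $\Sigma_b$, we may replace $S^*$ in the first integral by the expression in (5.1). Since $\phi-\xi\in H^1_0$, we then have
$$\int\operatorname{div}(S^*w)=\int\nabla^\perp\xi\cdot\nabla(a\,\nabla^\perp\phi\cdot w)+\int\operatorname{div}(\xi S'w).$$
The last integral is $O(\mathcal N^{1/2}\mathcal W)$ because $S'$ is symmetric. The preceding one obeys the same bound, by Lemma 5.4 and by (5.6) with $b=\nabla^\perp\phi$ and $b'=\nabla^\perp\xi$.

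We add (5.7) and (5.8) and absorb $\|\mathbb Dw\|_2$ by Cauchy's inequality. The result is
$$\frac d{dt}\big(\|w\|_2^2+\mathcal N\big)\lesssim\|w\|_2^2+\mathcal N.$$
Gronwall's inequality and (5.2) give $u=u^*$ and $\eta=\eta^*$. Then (1.3) gives $p=p^*$. ∎

### 5.5. Byproduct: selection by the zero surface tension limit

We recall Theorem 1.2 of [28] for the periodic layer. Let $N\ge3$. Suppose that the data satisfy the compatibility conditions of order $2N$, that $\eta_0$ has zero mean, and that $(u_0,\eta_0)$ has small norm $\epsilon$ in $H^{4N}\times H^{4N+1}$. Then for each $\sigma\in[0,1]$ there is a unique global solution whose parabolic Sobolev norms of order $4N$ are $O(\epsilon)$. Its norms of order $2N+4$ are $O(\epsilon(1+t)^{4-2N})$. As $\sigma\to0$, these solutions converge to the one with $\sigma=0$. By uniqueness, planar and symmetric data give planar and symmetric solutions. We take $N=10$, so that the solutions are regular.

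**Theorem 5.5.** *There are data $\eta_0=0$ and $u_0\in C_c^\infty(\Omega(0))$, arbitrarily small in any given Sobolev norm, and a time $T>0$, for which the following hold.*

1. *For $\alpha>2/3$, the zero surface tension limit is the only solution on $[0,T]$ with $\eta\in L^\infty C^\alpha$.*
2. *There is a continuum of other solutions on $[0,T]$ with $\eta\in L^\infty C^{2/3}$ for which (1.6) is constant.*

*Proof.* Let $a>0$ be small. Let $\theta$ be a smooth radial function with integral one, supported in $\{|y|<a/2\}$. Put $u_0=\epsilon U_0$, where
$$U_0=\nabla^\perp\big(\theta(y_1-a,y_2+a)-\theta(y_1+a,y_2+a)\big).$$
For circular flows the convective term is a radial gradient. The time derivatives determined by the data are therefore $\partial_t^ju(0)=\Delta^ju_0$ and $\partial_t^j\eta(0)=0$, and those of $p+y_2$ are supported in the two discs. So all compatibility conditions hold, for every $\sigma$. For small $|\epsilon|$ the theorem of [28] applies, and Theorem 1.3 gives the first assertion.

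Next we flatten the surface of the regular solution and integrate the equations over $0<t<\infty$. By the decay estimate, the nonlinear terms contribute $O(\epsilon^2)$, and $\eta$ vanishes at both ends. Let $\kappa(t)$ be the stretching rate at $y_1=0$. Elliptic regularity gives
$$\int_0^\infty\kappa(t)\,dt=\epsilon\,\partial_1U_1(0)+O(\epsilon^2).$$
Here $U$ solves $-\Delta U+\nabla P=U_0$ and $\operatorname{div}U=0$ in the flat layer, with $U=0$ on the bottom and $U_2=\partial_2U_1=0$ on the top.

Reflection across the top produces four vortices of alternating sign, centered at the points $z=(\pm a,\pm a)$. Near the origin, $U$ is the sum of the four fields $\pm\frac1{2\pi}\nabla^\perp\log|y-z|$ and a remainder that is bounded in $C^1$ uniformly in $a$. The four fields contribute equally to $\partial_1U_1(0)$, so $|\partial_1U_1(0)|=1/(\pi a^2)+O(1)$.

We fix $a$ so that this number is nonzero, and then take $\epsilon$ small and of the same sign as $\partial_1U_1(0)$. Then $\kappa(t_1)>0$ at some time $t_1$. Following the regular solution up to $t_1$ and applying Theorem 1.2 from there proves the second assertion. ∎

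## References

1. D. Albritton, E. Brué, M. Colombo, Non-uniqueness of Leray solutions of the forced Navier–Stokes equations, *Ann. of Math.* 196 (2022).
2. D. Armitage, S. Gardiner, *Classical Potential Theory*, Springer, 2001.
3. J. T. Beale, The initial value problem for the Navier–Stokes equations with a free surface, *Comm. Pure Appl. Math.* 34 (1981).
4. J. T. Beale, Large-time regularity of viscous surface waves, *Arch. Ration. Mech. Anal.* 84 (1984).
5. B. Benešová, M. Kampschulte, S. Schwarzacher, A variational approach to hyperbolic evolutions and fluid-structure interactions, *J. Eur. Math. Soc.* 26 (2024).
6. R. Brandão, J. Eggers, M. Fontelos, Local cusp solutions of viscous flow, *J. Fluid Mech.* 1029 (2026), A44.
7. M. Cadiot, A. Ionescu, H. Jia, S. Palasek, On the non-uniqueness of solutions of the axi-symmetric swirl-free Navier–Stokes equations, II, arXiv:2611.27984.
8. M. Caponi, F. Sapio, A dynamic model for viscoelastic materials with prescribed growing cracks, arXiv:1904.13104.
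9. A. Castro, D. Córdoba, C. Fefferman, F. Gancedo, J. Gómez-Serrano, Splash singularities for the free boundary Navier–Stokes equations, *Ann. PDE* 5 (2019).
10. P. Constantin, W. E, E. Titi, Onsager's conjecture on the energy conservation for solutions of Euler's equation, *Comm. Math. Phys.* 165 (1994).
11. D. Coutand, S. Shkoller, On the splash singularity for the free-surface of a Navier–Stokes fluid, *Ann. Inst. H. Poincaré C* 36 (2019).
12. L. Cummings, S. Howison, J. King, Conserved quantities in Stokes flow with free surfaces, *Phys. Fluids* 9 (1997).
13. G. Dal Maso, C. Larsen, Existence for wave equations on domains with arbitrary growing cracks, *Rend. Lincei Mat. Appl.* 22 (2011).
14. E. B. Dussan V., On the difference between a bounding surface and a material surface, *J. Fluid Mech.* 75 (1976).
15. J. Fischer, S. Hensel, Weak–strong uniqueness for the Navier–Stokes equation for two fluids with surface tension, *Arch. Ration. Mech. Anal.* 236 (2020).
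16. F. Gazzola, H.-C. Grunau, G. Sweers, *Polyharmonic Boundary Value Problems*, Springer, 2010.
17. M. Giaquinta, G. Modica, Non linear systems of the type of the stationary Navier–Stokes system, *J. Reine Angew. Math.* 330 (1982).
18. Y. Guo, I. Tice, Local well-posedness of the viscous surface wave problem without surface tension, *Anal. PDE* 6 (2013).
19. Y. Guo, I. Tice, Almost exponential decay of periodic viscous surface waves without surface tension, *Arch. Ration. Mech. Anal.* 207 (2013).
20. T. Y. Hou, X. Qin, P. Song, W. Zhang, A viscous cascade construction of nonunique Leray–Hopf solutions to the unforced 3D Navier–Stokes equations, arXiv:2611.06117.
21. S. Howison, S. Richardson, Cusp development in free boundaries, and two-dimensional slow viscous flows, *European J. Appl. Math.* 6 (1995).
22. J.-T. Jeong, H. K. Moffatt, Free-surface cusps associated with flow at low Reynolds number, *J. Fluid Mech.* 241 (1992).
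23. J. Kinnunen, O. Martio, Hardy's inequalities for Sobolev functions, *Math. Res. Lett.* 4 (1997).
24. W. T. Koiter, Discussion of "Rectangular tensile sheet with symmetric edge cracks", *J. Appl. Mech.* 32 (1965).
25. V. Kozlov, V. Maz'ya, J. Rossmann, *Spectral Problems Associated with Corner Singularities of Solutions to Elliptic Equations*, AMS, 2001.
26. G. Savaré, Regularity results for elliptic equations in Lipschitz domains, *J. Funct. Anal.* 152 (1998).
27. V. A. Solonnikov, Solvability of a problem on the motion of a viscous incompressible fluid bounded by a free surface, *Math. USSR-Izv.* 11 (1977).
28. Z. Tan, Y. Wang, Zero surface tension limit of viscous surface waves, *Comm. Math. Phys.* 328 (2014).
29. H. Tanabe, *Equations of Evolution*, Pitman, 1979.
30. M. L. Williams, Stress singularities resulting from various boundary conditions in angular corners of plates in extension, *J. Appl. Mech.* 19 (1952).
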